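\documentclass[fleqn,reqno,11pt,a4paper]{amsart}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Inertial selection of Jeffery orbits]{Analysis of a spheroid in shear flow with weak inertia: selection of Jeffery orbits and failure of the minimum-dissipation hypothesis}
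\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a rigid spheroid that turns freely about the centre of a large spherical cell filled with a Navier--Stokes fluid. A simple shear of strength $0<\delta\ll1$ is imposed on the cell wall. Without inertia, the axis of the spheroid follows one of a continuum of closed orbits. Jeffery conjectured in 1922 that inertia removes this degeneracy, and that it selects the orbit of least dissipation.

In this setting we prove the first statement and disprove the second. For all but finitely many aspect ratios in any given compact range, at most three orbits survive, and every global solution converges to one of them. Nearly spherical particles generically approach the orbit of \emph{largest} dissipation: prolate ones tumble and oblate ones roll. The selection takes place on the slow time scale $\tau=\delta^2t$. These results give a rigorous basis to predictions of formal perturbation theory.
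\end{abstract}

\maketitle

\section{Introduction}

This paper is about the rotation of a rigid particle in a sheared viscous fluid. The particle is a spheroid $\Pcal(n)$ with symmetry axis $n\in\mathbb S^2$, equatorial radius $1$ and polar semi-axis $1+\eps$. It is prolate for $\eps>0$ and oblate for $\eps<0$, and its density relative to the fluid is $\varrho>0$. It turns freely about its centre, which is also the centre of a ball $B_R$ filled with fluid. The velocity $u$, the pressure $p$ and the angular velocity $\omega$ of the particle satisfy
\begin{equation}\label{eq:NS}
\begin{cases}
u_t+(u\cdot\nabla)u=\dv\sigma,\quad \dv u=0 & \text{in } B_R\setminus\overline{\Pcal(n)},\\
u=\delta(S+O)x & \text{on }\partial B_R,\\
u=\omega\times x & \text{on }\partial\Pcal(n),\\
\frac{\mathrm d}{\mathrm dt}\int_{\Pcal(n)}\varrho\,x\times(\omega\times x)\dd x=\int_{\partial\Pcal(n)}x\times\sigma\nu,\quad \dot n=\omega\times n.
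\end{cases}
\end{equation}
Here $\sigma=2Du-pI$ is the stress, $Du$ is the symmetric gradient, the normal $\nu$ points into the fluid, and
\[
S=e_1\otimes e_2+e_2\otimes e_1,\qquad O=e_1\otimes e_2-e_2\otimes e_1 .
\]
The wall thus imposes the simple shear $2\delta x_2e_1$, whose vorticity is parallel to $e_3$.

Jeffery \cite{Jef} solved the problem without inertia and found
\begin{equation}\label{eq:Jeffery}
\dot n=\delta X_1(n),\qquad X_1(n)=On+\beta P_nSn,\qquad P_n=I-n\otimes n,
\end{equation}
with a shape factor $|\beta|<1$. The state $n=\pm e_3$ is an equilibrium, called \emph{log-rolling}. All other orbits are periodic. The one in the plane $n_3=0$ is called \emph{tumbling}, and those in between are called \emph{kayaking}. The particle therefore never forgets its initial orientation, and quantities such as the viscosity of a dilute suspension remain undetermined. Jeffery attributed this to the approximation and conjectured the following.
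\begin{itemize}
\item[(J1)] In the full equations the particle drifts across these orbits towards a distinguished motion.
\item[(J2)] This motion is the orbit of least mean dissipation, namely log-rolling for prolate and tumbling for oblate particles.
\end{itemize}
Statement (J2) is known as the \emph{minimum-dissipation hypothesis}. We examine both statements for system \eqref{eq:NS}. A large concentric sphere is the outer boundary that Jeffery himself used to compute the dissipation.

\subsection{Further literature on particles in shear flows}

Taylor's experiments \cite{Tay} seemed to confirm (J2). So did the perturbation calculations for nearly spherical particles by Saffman \cite{Saf} and by Subramanian and Koch \cite{SK}. The opposite conclusion was reached by Einarsson, Candelier, Lundell, Angilella and Mehlig \cite{Ein,Can}, whose work is the closest to ours, and by Dabade, Marath and Subramanian \cite{DMS}. These authors expand formally in the Reynolds number in an unbounded fluid and treat arbitrary aspect ratios. They predict that prolate particles tumble, that moderately oblate ones roll, and that both motions are stable for thin discs. The four-term form \eqref{eq:X2} of the inertial correction, its evaluation by the reciprocal theorem, and the limiting value $\frac8{21}$ in Proposition \ref{prop:coefficient} all appear in \cite{Ein}. We refer to \cite{Ros} for simulations and to \cite{DiG} for recent experiments.

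On the mathematical side, the derivation of \eqref{eq:Jeffery} is examined in \cite{JI}. Well-posedness of fluid--rigid body systems is treated in \cite{Tak}, and the effect of inertia on the steady orientations of a falling body in \cite{GV}. To our knowledge, neither (J1) nor the failure of (J2) has been proved for solutions of the Navier--Stokes equations.

Our strategy comes from the study of rimming flows by Joussen, Laudien, Lienstromberg and Velázquez \cite{JLLV}. There, a thin film in a rotating cylinder has a manifold of periodic orbits, and weak gravity of size $\delta$ causes no drift along it at first order. In a co-rotating frame one finds a second-order coefficient of definite sign, which selects one state and governs the motion on the time scale $\delta^2t$. We apply this scheme with the Jeffery orbits as the degenerate family. The slow dynamics in \cite{JLLV} are derived formally, and we justify ours by means of an invariant manifold. A related second-order selection occurs in ordinary differential equations for sheared nematic liquid crystals \cite{CFLW}.

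\subsection{Main results of the paper}

In Sections \ref{sec:model} and \ref{sec:setting} we pass to the frame of the particle, where \eqref{eq:NS} becomes a semilinear parabolic equation on a fixed domain. Section \ref{sec:stokes} treats the Stokes approximation and shows that \eqref{eq:Jeffery} holds exactly in the cell.

Section \ref{sec:slow} is devoted to small $\delta>0$. We label the Jeffery orbits by an angle $\vartheta\in[0,\frac\pi2]$, with $\vartheta=0$ for log-rolling and $\vartheta=\frac\pi2$ for tumbling. On average, this angle obeys
\[
\frac{\mathrm d\vartheta}{\mathrm d\tau}=G(\vartheta)\sin\vartheta\cos\vartheta,\qquad \tau=\delta^2t,
\]
with a monotone function $G$. Theorem \ref{thm:selection} shows that the signs of $G(0)$ and $G(\frac\pi2)$ determine the long-time behaviour of all global solutions of \eqref{eq:NS}.

The main results are in Section \ref{sec:sphere}. We prove that
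\[
G(\vartheta)=\eps\Bigl(c_R+\frac{\varrho-1}{15}(1-R^{-3})\Bigr)+\Ocal(\eps^2),\qquad \lim_{R\to\infty}c_R=\frac8{21}.
\]
This has two consequences for large cells, any density ratio and small $\delta$.
\begin{itemize}
\item Statement (J2) is false (Theorem \ref{thm:J2}). For nearly spherical particles the orbit of least dissipation is unstable, and the orbit of largest dissipation attracts generic solutions.
\item Statement (J1) is true for all but finitely many aspect ratios in any given compact range (Theorem \ref{thm:J1}). Only log-rolling, tumbling and at most one kayaking orbit survive.
\end{itemize}
The threshold for $\delta$ depends on $R$, so the unbounded fluid is not covered. Moreover, we determine \emph{which} orbit is stable only for nearly spherical particles.

\section{Physical model and the frame of the particle}\label{sec:model}

\noindent\textsc{Dimensionless variables.} Let $a$ be the equatorial radius, $\tilde\nu$ the kinematic viscosity and $\dot\gamma$ the shear rate. Measuring lengths in units of $a$ and times in units of $a^2/\tilde\nu$ gives \eqref{eq:NS}, where $2\delta=\dot\gamma a^2/\tilde\nu$ is the particle Reynolds number. Gravity is absent. We always assume $R>1$ and $-1<\eps<R-1$.

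\medskip
\noindent\textsc{Change of frame.} We extend $u$ by $\omega\times x$ inside the particle. We fix a unit vector $e$ and write $\Pcal=\Pcal(e)$ and $\Fcal=B_R\setminus\overline\Pcal$. Let $Q(t)\in\SO(3)$ be the rotation of the particle, so that $n=Qe$. We set
\[
S_Q=Q^TSQ,\qquad O_Q=Q^TOQ,\qquad v(t,y)=Q^Tu(t,Qy)-\delta O_Qy .
\]
Since the cell is a ball, the fluid occupies the fixed domain $\Fcal$ in the variable $y$. If a field $v$ is a rigid rotation in $\Pcal$, we write $v=w_v\times y=W_vy$ there. Then
\[
Q^T\dot Q=\Pi:=\delta O_Q+W_v,\qquad v=\delta S_Qy\quad\text{on }\partial B_R .
\]
With $\hat u=v+\delta O_Qy$, the acceleration in the new frame is $\hat u_t+\Pi\hat u+((\hat u-\Pi y)\cdot\nabla)\hat u$. As $\dot O_Q=O_Q\Pi-\Pi O_Q$, it equals
\[
\mathsf a=v_t+((v-W_vy)\cdot\nabla)v+W_vv+2\delta O_Qv+\delta^2O_Q^2y .
\]
Let $\rho=\varrho$ in $\Pcal$ and $\rho=1$ in $\Fcal$. The momentum and torque balances in \eqref{eq:NS} combine into
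\begin{equation}\label{eq:weak}
\int_{B_R}\rho\,\mathsf a\cdot\phi\dd y+2\int_{B_R}Dv:D\phi\dd y=0
\end{equation}
for all solenoidal $\phi\in H^1_0(B_R)$ that are rigid rotations in $\Pcal$.

\begin{remark}\label{rem:free}
If $u$ is odd in $x$ initially, it stays odd by uniqueness. The stress is then even, and the total force on the particle vanishes. Odd solutions of \eqref{eq:NS} therefore also describe a particle whose centre is free to move.
\end{remark}

\section{Notation and functional setting}\label{sec:setting}

Unless stated otherwise, constants may depend on $R$, $\varrho$ and $\eps$.

\medskip
\noindent\textsc{Function spaces.} Let $V$ be the space of test functions in \eqref{eq:weak}, with $\|z\|_V^2=2\int|Dz|^2=\int|\nabla z|^2$. Let $H$ be its closure in $L_2(B_R;\rho\dd y)$. The scalar product of $V$ defines a positive self-adjoint operator $\Acal$ in $H$ with $D(\Acal^{1/2})=V$. We denote its smallest eigenvalue by $4\mu$ and the dual of $D(\Acal^{1/4})$ by $X$. Then
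\begin{equation}\label{eq:semigroup}
\|\ee^{-t\Acal}\|_{V\to V}\le1,\qquad \|\ee^{-t\Acal}\|_{X\to V}\le Ct^{-3/4}\ee^{-2\mu t}.
\end{equation}
Interpolating between $H\subset L_2$ and $V\subset L_6$ gives $D(\Acal^{1/4})\subset L_3$. Hence every $F\in L_{3/2}(B_R)$ defines an element $\mathbb PF\in X$ by $\phi\mapsto\int\rho F\cdot\phi$.

\medskip
\noindent\textsc{Two Stokes flows.} For a trace-free symmetric matrix $E$, let $U[E]\in H^1(B_R)$ be the solenoidal field that equals $Ey$ on $\partial B_R$, is a rigid rotation in $\Pcal$, and satisfies $\int DU[E]:D\phi=0$ for all $\phi\in V$. For $\alpha\in\R^3$, let $\Phi[\alpha]\in V$ be defined by
\begin{equation}\label{eq:Phi}
2\int_{B_R}D\Phi[\alpha]:D\phi\dd y=\alpha\cdot w_\phi,\qquad\phi\in V.
\end{equation}
Both exist and are unique by the Lax--Milgram lemma. The first is the flow around the torque-free particle in the strain $E$. The second is driven by the torque $\alpha$.

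\medskip
\noindent\textsc{The evolution equation.} We write $v=\delta U[S_Q]+z$ with $z\in V$. Then \eqref{eq:weak} becomes
\begin{equation}\label{eq:abstract}
\dot Q=Q\,\Pi(Q,z,\delta),\qquad z_t+\Acal z=N(Q,z,\delta),
\end{equation}
where
\[
N=-\mathbb P\Bigl(\delta U[S_Q\Pi-\Pi S_Q]+((v-W_vy)\cdot\nabla)v+W_vv+2\delta O_Qv+\delta^2O_Q^2y\Bigr).
\]
The skew matrix $\Pi$ is linear in $(z,\delta)\in V\times\R$, and $N\in X$ is a bounded homogeneous quadratic map of $(z,\delta)$. Both are polynomial in $Q$. They are defined for all $Q\in\R^{3\times3}$ if we let $U$ act on the trace-free part of its argument. By a \emph{solution} of \eqref{eq:NS} we mean a solution of \eqref{eq:abstract} with $Q\in C^1([0,T);\SO(3))$ and $z\in C([0,T);V)\cap C^1((0,T);V)$.

\begin{proposition}[Well-posedness and eventual smallness]\label{prop:wp}
Every $(Q_0,z_0)\in\SO(3)\times V$ gives rise to a unique maximal solution. If $\delta>0$ is small, then every global solution satisfies
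\[
\liminf_{t\to\infty}\|z(t)\|_V\le C\delta^2 .
\]
\end{proposition}

\begin{proof}
The first statement follows from \eqref{eq:semigroup} and semilinear parabolic theory \cite[Theorems 3.3.3 and 3.5.2]{Hen}. For the second we test \eqref{eq:abstract} with $z$. The cubic terms cancel, because $W_z$ is skew and $z-W_zy$ is solenoidal and vanishes in $\Pcal$. The remaining terms of $N$ contribute at most $C(\delta\|z\|_V^2+\delta^2\|z\|_V)$. For small $\delta$ this gives $\frac{\mathrm d}{\mathrm dt}\|z\|_H^2+\|z\|_V^2\le C\delta^4$, and we average in time.
\end{proof}

\section{The Stokes approximation}\label{sec:stokes}

We first record how the two Stokes flows depend on the shape. We write $r=|y|$, $m=y/r$ and $\zeta=(m\cdot e)^2$.

\begin{lemma}[Variation of the shape]\label{lem:shape}
Let $u_\eps$ stand for $U[E]$ or $\Phi[\alpha]$. Near each $\eps_*\in(-1,R-1)$ there are diffeomorphisms $\Theta_\eps$ of $\overline{B_R}$, affine in $\eps$, that map $\Pcal_{\eps_*}$ onto $\Pcal_\eps$ and make
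\[
\eps\mapsto(u_\eps\circ\Theta_\eps,\,w_{u_\eps})\in H^2(\Fcal_{\eps_*})\times\R^3
\]
real analytic. The derivative $u'=\partial_\eps u_\eps|_{\eps=0}$ solves the Stokes equations in $1<r<R$, vanishes at $r=R$, exerts no torque, and satisfies
\begin{equation}\label{eq:hadamard}
u'=w'\times m-\zeta\,\partial_r(u_0-w_{u_0}\times y)\quad\text{at }r=1
\end{equation}
for some $w'\in\R^3$.
\end{lemma}

\begin{proof}
Let $\Theta_\eps(y)=y+\frac{\eps-\eps_*}{1+\eps_*}\chi(y)(y\cdot e)e$, where $\chi\in C_c^\infty(B_R)$ equals one near $\overline{\Pcal_{\eps_*}}$. On $\Fcal$ we consider the map
\[
(u,p,w,c)\mapsto\Bigl(-\Delta u+\nabla p,\ \dv u-c,\ (u-w\times y)|_{\partial\Pcal},\ u|_{\partial B_R},\ \int_{\partial B_R}y\times\sigma m\Bigr)
\]
from $H^2\times(H^1/\R)\times\R^3\times\R$ to $L_2\times H^1\times H^{3/2}\times H^{3/2}\times\R^3$. It is an isomorphism. Indeed, the Dirichlet problem for the Stokes system is uniquely solvable once $c$ is fixed by the flux condition, and the torque depends on $w$ through the invertible resistance matrix. After pulling back by $\Theta_\eps$, this map and hence its inverse depend analytically on $\eps$.

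The two flows correspond to the data $(0,0,0,Ey,0)$ and $(0,0,0,0,-\alpha)$, for which $c=0$. These data do not depend on $\eps$, which gives the equations for $u'$ in the shell and on the wall. Finally, we differentiate the condition on $\partial\Pcal$. The normal component of $\partial_\eps\Theta_\eps$ on the unit sphere is $\zeta$, and \eqref{eq:hadamard} follows.
\end{proof}

The problem in the frame of the particle is invariant under all orthogonal matrices $K$ with $Ke=\pm e$. Under the subgroup $\mathrm O(2)$ that fixes $e$, a trace-free symmetric matrix $E$ and a skew matrix $\Omega$ split into the irreducible components
\begin{equation}\label{eq:weights}
E_0=e\cdot Ee,\quad E_1=P_eEe,\quad E_2=P_eEP_e+\tfrac12E_0P_e,\qquad \Omega_0=P_e\Omega P_e,\quad\Omega_1=\Omega e .
\end{equation}
The index is the weight with respect to rotations about $e$. The next lemma rests on Bretherton's symmetry argument \cite{Bre}.

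\begin{lemma}[Jeffery's equation in the cell]\label{lem:beta}
There is a number $\beta$, analytic in $\eps$ and zero for $\eps=0$, such that $w_{U[E]}=\beta\,e\times Ee$. Moreover, locally uniformly in $\eps\in(-1,\infty)$,
\[
\beta=\frac{(1+\eps)^2-1}{(1+\eps)^2+1}+\Ocal(R^{-3/2})\quad\text{as }R\to\infty .
\]
\end{lemma}

\begin{proof}
The pseudovector $w_{U[E]}$ is linear and $\mathrm O(2)$-equivariant in $E$, so it is a multiple of $e\times E_1$. For a sphere it does not depend on $e$, which forces $\beta=0$. Analyticity follows from Lemma \ref{lem:shape}.

Let $U_\infty$ be Jeffery's torque-free solution in $\R^3$ \cite{Jef}. Its shape factor is the stated quotient, and $|\nabla^j(U_\infty-Ey)|\le Cr^{-2-j}$ for $j=0,1$ and large $r$, locally uniformly in $\eps$. We cut off $U_\infty-Ey$ in $\frac R2<r<R$ and correct the divergence with Bogovskii's operator. This gives a solenoidal field $\tilde U$ with $\tilde U=U_\infty$ in $B_{R/2}$, $\tilde U=Ey$ on $\partial B_R$ and $\|\nabla(\tilde U-U_\infty)\|_{L_2(B_R)}\le CR^{-3/2}$. The field $\phi=U[E]-\tilde U$ lies in $V$ and satisfies $\int|D\phi|^2=\int D(U_\infty-\tilde U):D\phi$. Hence $|w_\phi|\le C\|\phi\|_V\le CR^{-3/2}$.
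\end{proof}

Setting $z=0$ in the first equation of \eqref{eq:abstract} now yields exactly \eqref{eq:Jeffery}. For $|\beta|<1$ we parametrise the closed upper hemisphere by
\begin{equation}\label{eq:coordinates}
n=\frac{\bigl(\sqrt{1+\beta}\,\sin\vartheta\cos s,\ -\sqrt{1-\beta}\,\sin\vartheta\sin s,\ \cos\vartheta\bigr)}{\sqrt{1+\beta\sin^2\vartheta\cos2s}},\qquad 0\le\vartheta\le\frac\pi2,\quad s\in\R/2\pi\mathbb Z .
\end{equation}
These are polar coordinates composed with a diffeomorphism of the sphere. We also use $q=(n_1,n_2,0)/n_3$. If a matrix $K$ has vanishing third row and column, then $\dot n=P_nKn$ is equivalent to $\dot q=Kq$. Thus \eqref{eq:Jeffery} reads $\dot q=\delta(O+\beta S)q$, that is,
\[
\dot\vartheta=0,\qquad \dot s=\delta\sqrt{1-\beta^2}.
\]

\section{Two-time scale dynamics for small Reynolds number}\label{sec:slow}

\subsection{Convergence to a slow manifold}

We use the following form of the invariant manifold theorem \cite[Theorems 6.1.2, 6.1.4 and 6.1.7]{Hen}. Let $F_1\colon\R^d\times V\to\R^d$ and $F_2\colon\R^d\times V\to X$ be smooth and bounded, with bounded derivatives of every order. For sufficiently small $\kappa>0$ consider
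\begin{equation}\label{eq:henry}
\dot x=\kappa F_1(x,z),\qquad z_t+\Acal z=\kappa F_2(x,z).
\end{equation}
Then the solutions that are defined on $\R$ and have bounded $z$ fill the graph of a map $h\in C^6(\R^d;V)$ with Lipschitz constant at most one. For every solution $(x,z)$ there is a solution $(\bar x,\bar z)$ on this graph with
\[
|x(t)-\bar x(t)|+\|z(t)-\bar z(t)\|_V\le C\ee^{-\mu t}\|z(0)-h(x(0))\|_V,\qquad t\ge0 .
\]

\begin{theorem}[Slow manifold]\label{thm:manifold}
There are $\kappa>0$ and $h\in C^6(\SO(3)\times(-\kappa,\kappa);V)$ such that the following holds for $|\delta|<\kappa$.
\begin{itemize}
\item[(i)] The graph $\Mcal_\delta$ of $h(\cdot,\delta)$ is invariant under \eqref{eq:abstract}, and $h=\delta^2\Acal^{-1}N(Q,0,1)+\Ocal(\delta^3)$.
\item[(ii)] Every solution with $\|z_0\|_V<\kappa$ is global. There is a unique solution $(\bar Q,\bar z)$ on $\Mcal_\delta$ with
\[
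|Q(t)-\bar Q(t)|+\|z(t)-\bar z(t)\|_V\le C\ee^{-\mu t}\|z_0-h(Q_0,\delta)\|_V .
\]
\item[(iii)] The map $(Q_0,z_0)\mapsto\bar Q(0)$ is continuous. For fixed $z_0$ it is a homeomorphism of $\SO(3)$.
\item[(iv)] On $\Mcal_\delta$ the velocity $u$ is odd in $x$ and is a Lipschitz function of $\pm n$ with values in $L_2(B_R)$. The axis solves an autonomous equation on $\mathbb S^2$ that is invariant under $-I$ and under $\Sigma=\operatorname{diag}(-1,-1,1)$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Step 1: Construction.} We substitute $z=\kappa\tilde z$ and $\delta=\kappa\tilde\delta$ and regard $x=(Q,\tilde\delta)\in\R^{10}$ as an unknown. By homogeneity, both right-hand sides in \eqref{eq:abstract} acquire a factor $\kappa$. We multiply them by $\chi(|Q|^2+\tilde\delta^2+\|\tilde z\|_V^2)$, where $\chi\in C_c^\infty(\R)$ equals one on $[0,10]$. The resulting system has the form \eqref{eq:henry}, and we fix $\kappa$ small.

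The quantities $QQ^T$ and $\tilde\delta$ are conserved. So if $Q\in\SO(3)$, the approximating solution also lies in $\SO(3)$ and has the same $\tilde\delta$. By \eqref{eq:semigroup} we have $\|\tilde z(t)\|_V\le\|\tilde z(0)\|_V+C\kappa$ in general, and $\|\tilde z\|_V\le C\kappa$ on the graph. The cut-off is therefore inactive for the solutions in (i) and (ii).

The flow $\Psi_t$ on the graph has Lipschitz constant at most $\ee^{C\kappa|t|}$. Here $C$ does not depend on $\kappa$, so we may assume $C\kappa<\mu$. Consequently
\begin{equation}\label{eq:phase}
\bar Q(0)=\lim_{t\to\infty}\Psi_{-t}(Q(t)),
\end{equation}
uniformly in the initial data. This proves uniqueness in (ii).

\smallskip
\textbf{Step 2: Expansion.} For $\delta=0$ every $(Q,0)$ is an equilibrium, so $h(\cdot,0)=0$. Invariance means that
\[
h=\Acal^{-1}\bigl(N(Q,h,\delta)-\partial_Qh\,[Q\,\Pi(Q,h,\delta)]\bigr).
\]
Since $h$, $\partial_Qh$ and $\Pi$ are $\Ocal(\delta)$, we get $h=\Ocal(\delta^2)$. Taylor's formula then gives $\partial_Qh=\Ocal(\delta^2)$, and a second use of the identity yields (i).

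\smallskip
\textbf{Step 3: Proof of (iii).} Continuity follows from \eqref{eq:phase}. Take two solutions with the same $z_0$ and with $d=|Q_1-Q_2|$ positive at $t=0$. As long as $\|\tilde z_1-\tilde z_2\|_V\le d$, we have $|\dot d|\le C\kappa d$, and so $d(t')\le\ee^{C\kappa(t-t')}d(t)$ for $t'\le t$. Duhamel's formula and \eqref{eq:semigroup} then give
\[
\|\tilde z_1(t)-\tilde z_2(t)\|_V\le C\kappa\,d(t)\le\tfrac12d(t).
\]
Hence the inequality persists for all times, and $d(t)\ge\ee^{-C\kappa t}d(0)$. The two solutions thus cannot have the same $\bar Q$. A continuous injection of $\SO(3)$ into itself is a homeomorphism by invariance of domain.

\smallskip
\textbf{Step 4: Symmetries.} The cut-off system is invariant under $Q\mapsto-Q$, under $Q\mapsto\Sigma Q$, and under $(Q,z)\mapsto(QK,K^Tz(K\,\cdot))$ for orthogonal $K$ with $Ke=\pm e$. The set of entire bounded solutions inherits these symmetries. Combining $K=-I$ with $Q\mapsto-Q$ shows that $h$ is an odd function of $y$. Taking $K\in\SO(3)$ shows that $\dot n$ is a function of $n$ and that $u$ is a function of $\pm n$, with the stated invariances. The Lipschitz bound holds because rotations act in a Lipschitz way from $H^1$ to $L_2$.
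\end{proof}

\subsection{Slow dynamics on the manifold}

The angular velocity of $\Acal^{-1}N(Q,0,1)$ can be read off by testing with $\Phi[\alpha]$. By \eqref{eq:Phi} it equals $w_2[S_Q,O_Q]$, where
\begin{equation}\label{eq:w2}
\alpha\cdot w_2[E,\Omega]=-\int_{B_R}\rho\,F[E,\Omega]\cdot\Phi[\alpha]\dd y .
\end{equation}
Here, with $U=U[E]$ and $W=W_U$,
\begin{equation}\label{eq:F}
F[E,\Omega]=U[E(\Omega+W)-(\Omega+W)E]+((U-Wy)\cdot\nabla)U+WU+2\Omega U+\Omega^2y .
\end{equation}

\begin{lemma}[The inertial correction]\label{lem:X2}
On $\Mcal_\delta$ we have $\dot n=\delta X_1(n)+\delta^2X_2(n)+\delta^3X_3(n,\delta)$, where $X_3$ is of class $C^3$ and
\begin{equation}\label{eq:X2}
X_2(n)=b_1(n\cdot Sn)P_nSn+b_2(n\cdot Sn)On+b_3P_nOSn+b_4P_nS^2n .
\end{equation}
The coefficients $b_j$ are analytic in $\eps$ and vanish for $\eps=0$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:manifold} and Taylor's formula give the expansion with $X_2=Q(w_2[S_Q,O_Q]\times e)$. The map $(E,\Omega)\mapsto w_2\times e\in e^\perp$ is quadratic and $\mathrm O(2)$-equivariant. The products of the components \eqref{eq:weights} that contain weight one are
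\[
E_0E_1,\quad E_2E_1,\quad E_0\Omega_1,\quad E_2\Omega_1,\quad \Omega_0E_1,\quad \Omega_0\Omega_1,
\]
and each contains it exactly once. After a triangular change of basis we obtain
\begin{equation}\label{eq:aj}
w_2\times e=P_e\bigl(a_1E_0E+a_2E^2+a_3E_0\Omega+a_4E\Omega+a_5\Omega E+a_6\Omega^2\bigr)e .
\end{equation}
The $a_j$ are analytic in $\eps$ by \eqref{eq:w2} and Lemma \ref{lem:shape}. Since $SO=-OS$ and $O^2=-S^2$, formula \eqref{eq:X2} follows with $b_1=a_1$, $b_2=a_3$, $b_3=a_5-a_4$ and $b_4=a_2-a_6$.

For a sphere, $Qw_2[S_Q,O_Q]$ does not depend on $Q$ and is fixed by $\Sigma$. It is therefore parallel to $e_3$, and $X_2(n)=c\,On$ for some constant $c$. In the variable $q$ this reads
\[
\frac{2q_1q_2}{1+|q|^2}(b_1S+b_2O)q+(b_3OS+b_4S^2)q=c\,Oq .
\]
The linear part gives $b_3=b_4=c=0$, and then $b_1=b_2=0$.
\end{proof}

For $|\beta|<1$ we define the \emph{drift function}
\begin{equation}\label{eq:G}
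G(\vartheta)=b_4+(b_1-\beta b_2)\frac{\sin^2\vartheta}{1+\sqrt{1-\beta^2\sin^4\vartheta}} .
\end{equation}
It is either constant or has a non-vanishing derivative on $(0,\frac\pi2)$. In what follows we identify $n$ with $-n$, and stability means orbital asymptotic stability in the variables $(Q,z)$.

\begin{theorem}[Selection of orbits]\label{thm:selection}
Assume that $|\beta|<1$ and $G(0)G(\frac\pi2)\ne0$. Then there is $\delta_0>0$ such that the following holds for $0<\delta<\delta_0$.
\begin{itemize}
\item[(i)] System \eqref{eq:NS} has a steady log-rolling solution with $n=e_3$. It is stable if $G(0)<0$ and unstable if $G(0)>0$.
\item[(ii)] It has a periodic tumbling solution with $n_3=0$. This is stable if $G(\frac\pi2)>0$ and unstable if $G(\frac\pi2)<0$.
\item[(iii)] If $G(0)G(\frac\pi2)<0$, it also has a periodic kayaking solution, which is stable if $G(0)>0$ and unstable otherwise.
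\item[(iv)] For every global solution there is a time shift $(n_*,u_*)$ of one of these solutions such that $|n(t)-n_*(t)|+\|u(t)-u_*(t)\|_{L_2}$ decays exponentially. In particular, there are no other steady or periodic solutions.
\item[(v)] The initial data whose limit is stable form an open and dense subset of $\SO(3)\times\{\|z_0\|_V<\kappa\}$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Step 1: Averaging.} By Theorem \ref{thm:manifold} (iv), the vector field on $\mathbb S^2$ vanishes at the poles and is tangent to the equator. In the coordinates \eqref{eq:coordinates} we may therefore divide its $\vartheta$-component by $\sin\vartheta\cos\vartheta$. We obtain
\[
\dot\vartheta=\delta^2\sin\vartheta\cos\vartheta\,\bigl(\Gamma(\vartheta,s)+\Ocal(\delta)\bigr),\qquad \dot s=\delta\bigl(\sqrt{1-\beta^2}+\Ocal(\delta)\bigr),
\]
with errors bounded in $C^1$ up to $\vartheta=0$ and $\vartheta=\frac\pi2$. Here $\Gamma$ is the derivative of $\log\tan\vartheta$ along $X_2$.

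To compute it, note that $\tan^2\vartheta=\frac{q_1^2}{1+\beta}+\frac{q_2^2}{1-\beta}$. The derivatives of $\log\tan\vartheta$ along $\dot q=Sq$, $Oq$, $OSq$ and $S^2q$ are, in this order,
\[
-\frac{\sin2s}{\sqrt{1-\beta^2}},\qquad \frac{\beta\sin2s}{\sqrt{1-\beta^2}},\qquad\cos2s,\qquad1 .
\]
Moreover,
\begin{equation}\label{eq:nSn}
n\cdot Sn=-\frac{\sqrt{1-\beta^2}\,\sin^2\vartheta\sin2s}{1+\beta\sin^2\vartheta\cos2s}.
\end{equation}
Hence
\[
\Gamma=b_4+b_3\cos2s+(b_1-\beta b_2)\frac{\sin^2\vartheta\sin^22s}{1+\beta\sin^2\vartheta\cos2s}.
\]
For $|c|<1$ the mean of $\sin^22s/(1+c\cos2s)$ over $s$ is $1/(1+\sqrt{1-c^2})$. So the mean of $\Gamma$ is $G$.

\smallskip
\textbf{Step 2: The return map.} During one revolution in $s$, the angle $\vartheta$ differs from its initial value by $\Ocal(\delta)$, in $C^1$ with respect to that value. The return map $\mathcal R$ is thus an increasing diffeomorphism of $[0,\frac\pi2]$ of the form
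\[
\tan\mathcal R(\vartheta)=\tan\vartheta\,\exp\Bigl(\frac{2\pi\delta}{\sqrt{1-\beta^2}}\,G_\delta(\vartheta)\Bigr),\qquad\|G_\delta-G\|_{C^1}\le C\delta .
\]
Its fixed points are the two endpoints and the zeros of $G_\delta$. If $G(0)G(\frac\pi2)>0$, then $G_\delta$ has no zero for small $\delta$. Otherwise it has exactly one zero, which is simple. All fixed points are hyperbolic, with the stability stated in (i)--(iii).

Every orbit of $\mathcal R$ converges monotonically to a fixed point, and a repelling fixed point attracts only itself. By hyperbolicity, every solution on $\mathbb S^2$ converges exponentially, with asymptotic phase, to the pole or to one of the periodic orbits.

\smallskip
\textbf{Step 3: The full system.} By Theorem \ref{thm:manifold} (iv), these orbits yield steady and periodic solutions of \eqref{eq:NS}. Their stability carries over by Theorem \ref{thm:manifold} (ii), and their instability by the invariance of $\Mcal_\delta$. For small $\delta$, Proposition \ref{prop:wp} shows that every global solution enters the set $\{\|z\|_V<\kappa\}$. Theorem \ref{thm:manifold} (ii) and Step 2 then give (iv).

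Finally, the limit is unstable exactly when $\bar Q(0)e$ lies on one of the repelling orbits. This condition defines a closed, nowhere dense subset of $\SO(3)$. So (v) follows from Theorem \ref{thm:manifold} (iii).
\end{proof}

\section{Nearly spherical particles and Jeffery's conjecture}\label{sec:sphere}

\subsection{Computation of the drift}

We write $\nabla_m$ for the gradient and $\mean{\cdot}$ for the mean on the unit sphere. Stokes flows in the shell $1<r<R$ decouple into Lamb's modes \cite{HB}. For a spherical harmonic $Z$ of degree $l$ these are the \emph{poloidal} fields $f(r)Zm+g(r)\nabla_mZ$ and the \emph{toroidal} fields $k(r)\,m\times\nabla_mZ$. In the toroidal case, $k$ is a combination of $r^l$ and $r^{-l-1}$. In the poloidal case with $l=2$,
\[
f\in\operatorname{span}\{r^3,r,r^{-2},r^{-4}\},\qquad g=\tfrac16(2f+rf').
\]
Only the toroidal mode with $l=1$ and $k=r^{-2}$ exerts a torque.

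We need two poloidal profiles of degree two and one toroidal profile of degree three. They are fixed by
\begin{align*}
&(f_0,g_0)(1)=(0,0), && (f_1,g_1)(1)=(0,1), && k(1)=1,\\
&(f_0,g_0)(R)=(R,\tfrac R2), && (f_1,g_1)(R)=(0,0), && k(R)=0 .
\end{align*}
We set $\gamma=g_0'(1)$, $\eta=((rg_0)'-f_0)/r$, $\Xi=g_0f_1-f_0g_1$ and
\begin{equation}\label{eq:cR}
c_R=\int_1^R\Bigl(\frac{16\gamma}{175}\,\frac{f_0k}{r}+\frac{2\gamma}{35}\,\frac{\Xi}{r}+\frac4{35}\,r^2\eta\,\Xi\Bigr)\dd r .
\end{equation}

\begin{proposition}[Drift of a nearly spherical particle]\label{prop:coefficient}
As $\eps\to0$ we have, uniformly in $\vartheta$,
\[
G(\vartheta)=\eps\Bigl(c_R+\frac{\varrho-1}{15}(1-R^{-3})\Bigr)+\Ocal(\eps^2).
\]
Moreover, $c_R\to\frac8{21}$ and $\gamma\to\frac52$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:beta} and \ref{lem:X2} give $\beta b_2=\Ocal(\eps^2)$ and $b_1=b_4=0$ at $\eps=0$. By \eqref{eq:G} it remains to find the derivatives of $b_1=a_1$ and $b_4=a_2-a_6$ at $\eps=0$. In view of \eqref{eq:aj}, it suffices to consider pure rotation and pure strain separately.

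Let $Y=m\cdot Em$, $\xi=\alpha\times m$ and $L_\alpha=\xi\cdot\nabla_m$. For the sphere, the two Stokes flows are
\[
U_0=f_0Ym+g_0\nabla_mY,\qquad \Phi_0=\frac1{8\pi}(r^{-2}-rR^{-3})\,\xi\qquad\text{in }\Fcal,
\]
with $w_{U_0}=0$ and $w_{\Phi_0}=\frac1{8\pi}(1-R^{-3})\alpha$.

\smallskip
\textbf{Step 1: Pure rotation.} The field $\Omega^2y$ is a gradient, so \eqref{eq:w2} gives
\[
\alpha\cdot w_2[0,\Omega]=-(\varrho-1)\,w_{\Phi[\alpha]}\cdot\int_\Pcal y\times\Omega^2y\dd y .
\]
The integral equals $\frac15|\Pcal|\bigl((1+\eps)^2-1\bigr)\,e\times\Omega^2e$. Hence $a_6=-\frac{\varrho-1}{15}(1-R^{-3})\eps+\Ocal(\eps^2)$.

\smallskip
\textbf{Step 2: Pure strain.} By \eqref{eq:F},
\[
F[E,0]=(U\cdot\nabla)U+\bigl\{U[EW-WE]-(Wy\cdot\nabla)U+WU\bigr\}.
\]
For a sphere the expression in braces vanishes for every skew matrix $W$. This follows by differentiating $U_0[Q^TEQ](y)=Q^TU_0[E](Qy)$ with respect to $Q$. As $W=\Ocal(\eps)$, the braces contribute $\Ocal(\eps^2)$ to \eqref{eq:w2}. In $\Pcal$ we have $(U\cdot\nabla)U=W^2y=\Ocal(\eps^2)$, so we may replace $\rho$ by one. An integration by parts gives
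\[
\alpha\cdot w_2[E,0]=\int_\Fcal U\cdot(D\Phi)U\dd y+\Ocal(\eps^2).
\]
We differentiate at $\eps=0$. No boundary term arises, because $U_0=0$ at $r=1$. The derivative is $I_1+I_2$, where
\[
I_1=2\int_\Fcal U_0\cdot(D\Phi_0)U'\dd y,\qquad I_2=\int_\Fcal U_0\cdot(D\Phi')U_0\dd y .
\]
By \eqref{eq:hadamard}, up to rigid rotations, the boundary values at $r=1$ are
\[
U'=\psi:=-\gamma\zeta\nabla_mY,\qquad 8\pi\Phi'=3\zeta\xi .
\]
Both fields are torque-free and vanish at $r=R$. They therefore have no toroidal component of degree one, and the rigid rotations play no role.

\smallskip
\textbf{Step 3: Means over the sphere.} For symmetric $M$ and trace-free symmetric $K$ we have
\begin{equation}\label{eq:moments}
\mean{(m\cdot Mm)(m\cdot Km)}=\tfrac2{15}\tr(MK),\qquad \mean{Y^2\,m\cdot Km}=\tfrac8{105}\tr(E^2K).
\end{equation}
Now $L_\alpha\zeta=m\cdot Km$ with $K=e\otimes(e\times\alpha)+(e\times\alpha)\otimes e$, and $\tr(MK)=-2\alpha\cdot(e\times Me)$. Also $|\nabla_mY|^2=4(m\cdot E^2m-Y^2)$ and $E(e\times Ee)=-e\times E^2e$. With $\Lambda=\alpha\cdot(e\times E^2e)$ we find
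\begin{equation}\label{eq:means}
\mean{Y^2L_\alpha\zeta}=-\tfrac{16}{105}\Lambda,\qquad \mean{|\nabla_mY|^2L_\alpha\zeta}=-\tfrac{16}{35}\Lambda,\qquad \mean{YL_{E\alpha}\zeta}=\tfrac4{15}\Lambda .
\end{equation}

\smallskip
\textbf{Step 4: The integral $I_1$.} Since $D\Phi_0=-\frac3{16\pi}r^{-3}(m\otimes\xi+\xi\otimes m)$, we have
\[
I_1=-\frac32\int_1^R\Bigl(f_0\mean{Y\xi\cdot U'}+g_0\mean{L_\alpha Y\;m\cdot U'}\Bigr)\frac{\dd r}r .
\]
The tangential field $Y\xi$ has divergence $L_\alpha Y$, a harmonic of degree two. Its scalar curl is an odd polynomial of degree three, and $\mean{m\times Y\xi}=-\frac2{15}E\alpha$. Therefore
\[
Y\xi=-\tfrac16\nabla_mL_\alpha Y-\tfrac15(E\alpha)\times m+T,
\]
where $T$ is toroidal of degree three. The operator $L_\alpha$ is skew-adjoint and generates isometries. So \eqref{eq:means} yields
\begin{align*}
\mean{\psi\cdot Y\xi}&=\tfrac\gamma2\mean{Y^2L_\alpha\zeta}=-\tfrac8{105}\gamma\Lambda,\\
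\mean{\psi\cdot(-\tfrac16\nabla_mL_\alpha Y)}&=-\tfrac\gamma{12}\mean{|\nabla_mY|^2L_\alpha\zeta}=\tfrac4{105}\gamma\Lambda,\\
\mean{\psi\cdot(-\tfrac15(E\alpha)\times m)}&=-\tfrac\gamma5\mean{YL_{E\alpha}\zeta}=-\tfrac4{75}\gamma\Lambda .
\end{align*}
Subtracting the last two lines from the first gives $\mean{\psi\cdot T}=-\frac{32}{525}\gamma\Lambda$. If $\nabla_mZ$ is the poloidal part of $\psi$ of degree two, the second line says that $\mean{ZL_\alpha Y}=-\frac4{105}\gamma\Lambda$. The corresponding part of $U'$ is $f_1Zm+g_1\nabla_mZ$. On the sphere of radius $r$ we thus have
\[
\mean{Y\xi\cdot U'}=\gamma\Lambda\bigl(\tfrac4{105}g_1-\tfrac{32}{525}k\bigr),\qquad \mean{L_\alpha Y\;m\cdot U'}=-\tfrac4{105}\gamma\Lambda f_1,
\]
and consequently
\[
I_1=\gamma\Lambda\int_1^R\Bigl(\frac{16}{175}f_0k+\frac2{35}\Xi\Bigr)\frac{\dd r}r .
\]

\smallskip
\textbf{Step 5: The integral $I_2$.} Since $U_0=0$ at $r=1$ and $\Phi'=0$ at $r=R$, integration by parts gives $I_2=\int_\Fcal(U_0\times\curl U_0)\cdot\Phi'$. From $\curl U_0=\eta\,m\times\nabla_mY$ we get
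\[
U_0\times\curl U_0=\eta\bigl(g_0|\nabla_mY|^2m-f_0Y\nabla_mY\bigr).
\]
The tangential part is a surface gradient, so only the poloidal part of $\Phi'$ contributes. The surface divergence of $3\zeta\xi$ is $3L_\alpha\zeta$. Hence this part equals $\frac1{8\pi}(f_1\tilde Zm+g_1\nabla_m\tilde Z)$ with $\tilde Z=-\frac12L_\alpha\zeta$. By \eqref{eq:means},
\[
\mean{|\nabla_mY|^2\tilde Z}=\tfrac8{35}\Lambda,\qquad\mean{Y\nabla_mY\cdot\nabla_m\tilde Z}=3\mean{Y^2\tilde Z}=\tfrac8{35}\Lambda .
\]
It follows that $I_2=\frac4{35}\Lambda\int_1^Rr^2\eta\,\Xi\dd r$.

Altogether, the derivative of $w_2[E,0]$ at $\eps=0$ is $c_R\,e\times E^2e$. Comparing with \eqref{eq:aj}, the derivative of $a_1$ is zero and that of $a_2$ is $c_R$. Together with Step 1, this proves the expansion of $G$.

\smallskip
\textbf{Step 6: Large cells.} The profiles for the unbounded fluid are
\begin{align*}
&f_0^\infty=r-\tfrac52r^{-2}+\tfrac32r^{-4}, && g_0^\infty=\tfrac12(r-r^{-4}), && \eta^\infty=\tfrac52r^{-3},\\
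&f_1^\infty=3(r^{-2}-r^{-4}), && g_1^\infty=k^\infty=r^{-4}, && \Xi^\infty=\tfrac32r^{-1}-\tfrac52r^{-3}+r^{-6}.
\end{align*}
We expand $f_i-f_i^\infty$ in the basis $r^{-2}$, $r^{-4}$, $r/R$, $(r/R)^3$. This difference and its image under $r\partial_r$ vanish at $r=1$ and are $\Ocal(R^{-2})$ at $r=R$. The matrix of these four conditions converges to an invertible block-diagonal matrix. So all four coefficients are $\Ocal(R^{-2})$.

Uniformly on $[1,R]$, the functions $f_i$, $g_i$ and $r\eta$ therefore differ from their limits by $\Ocal(R^{-2})$, and $\gamma\to\frac52$. Also $0\le k\le r^{-4}$ and $k\to k^\infty$. Hence the integrand in \eqref{eq:cR} is bounded by $Cr^{-2}$, uniformly for large $R$. Since
\[
\int_1^\infty f_0^\infty k^\infty\frac{\dd r}r=\frac5{48},\qquad\int_1^\infty\Xi^\infty\frac{\dd r}r=\frac56,
\]
dominated convergence gives $c_R\to\frac1{42}+\frac5{42}+\frac{10}{42}=\frac8{21}$.
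\end{proof}

From now on we fix $R_0$ such that $c_R>\frac1{15}$ and $\gamma\ne0$ for all $R\ge R_0$. The coefficient of $\eps$ in Proposition \ref{prop:coefficient} is then positive for every $\varrho>0$.

\subsection{The minimum-dissipation hypothesis}

Up to the factor $\delta^2$, the Stokes flow dissipates energy at the rate $\Dcal(n)=2\int|DU[S_Q]|^2$. Let $\overline\Dcal(\vartheta)$ be its time average over the Jeffery orbit with label $\vartheta$. The next lemma is the analogue, for a finite cell, of Jeffery's ordering of the orbits.

\begin{lemma}[Dissipation along Jeffery orbits]\label{lem:dissipation}
Let $R\ge R_0$ and let $|\eps|$ be small. Then $\overline\Dcal$ is strictly increasing on $[0,\frac\pi2]$ if $\eps>0$, and strictly decreasing if $\eps<0$.
\end{lemma}

\begin{proof}
By \eqref{eq:weights}, we have $2\int|DU[E]|^2=d_0|E|^2+d_1|Ee|^2+d_2(e\cdot Ee)^2$. The coefficients are analytic in $\eps$, and $d_1=d_2=0$ for the sphere. On the unit sphere, $2|DU_0|^2=|\partial_rU_0|^2$, and the tangential stress is $\partial_rU_0=\gamma\nabla_mY$. By \eqref{eq:hadamard} and an integration by parts, the derivative at $\eps=0$ is
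\[
4\int_\Fcal DU_0:DU'\dd y-\int_{\mathbb S^2}\zeta|\partial_rU_0|^2=\int_{\mathbb S^2}\zeta|\partial_rU_0|^2=4\pi\gamma^2\mean{\zeta|\nabla_mY|^2}.
\]
By \eqref{eq:moments}, the last mean is $\frac8{35}|Ee|^2$ plus a multiple of $|E|^2$. Thus $d_1=\frac{32\pi}{35}\gamma^2\eps+\Ocal(\eps^2)$ and $d_2=\Ocal(\eps^2)$.

By \eqref{eq:coordinates} and \eqref{eq:nSn}, the averages of $|Sn|^2=1-n_3^2$ and $(n\cdot Sn)^2$ over $s$ are smooth functions of $(\sin^2\vartheta,\beta)$. For $\beta=0$ the first equals $\sin^2\vartheta$. So the derivative of $\overline\Dcal$ with respect to $\sin^2\vartheta$ is $d_1+\Ocal(\eps^2)$, which has the sign of $\eps$.
\end{proof}

\begin{theorem}[Failure of the minimum-dissipation hypothesis]\label{thm:J2}
Let $R\ge R_0$ and $\varrho>0$. There is $\eps_0>0$ such that for every $0<|\eps|<\eps_0$ there is $\delta_0>0$ with the following property. For $0<\delta<\delta_0$, log-rolling and tumbling are the only steady or periodic solutions of \eqref{eq:NS}, and every global solution converges exponentially to one of them. Moreover:
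\begin{itemize}
\item[(i)] If the particle is prolate, then tumbling is stable and log-rolling is unstable.
\item[(ii)] If the particle is oblate, then log-rolling is stable and tumbling is unstable.
\item[(iii)] The stable solution attracts an open and dense set of the initial data with $\|z_0\|_V<\kappa$.
\item[(iv)] The stable solution corresponds to the Jeffery orbit of largest mean dissipation, and the unstable one to the orbit of least mean dissipation.
\end{itemize}
\end{theorem}

\begin{proof}
For small $|\eps|\neq0$ we have $|\beta|<1$, and by Proposition \ref{prop:coefficient} the function $G$ has the sign of $\eps$ on all of $[0,\frac\pi2]$. The claims follow from Theorem \ref{thm:selection} and Lemma \ref{lem:dissipation}.
\end{proof}

\begin{remark}
The instability takes place within $\Mcal_\delta$, which consists of odd velocity fields. By Remark \ref{rem:free}, the orbit of least dissipation is therefore also unstable when the centre of the particle is free to move.
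\end{remark}

\begin{remark}
Let $\varrho=1$ and $\mathrm{Re}=2\delta$. To leading order, the growth exponent of log-rolling is $\delta^2G(0)$. In units of the shear rate $2\delta$, and for $R\to\infty$, this is $\frac2{21}\eps\,\mathrm{Re}$ to first order in $\eps$. This agrees with the formal result of \cite{Ein}.
\end{remark}

\subsection{General aspect ratios}

The computation near the sphere also shows that the non-degeneracy assumption of Theorem \ref{thm:selection} can fail only for exceptional shapes.

\begin{theorem}[Inertia removes the degeneracy]\label{thm:J1}
Let $J\subset(-1,\infty)$ be a compact interval. There is $R_1$ such that, for every $R\ge R_1$ and $\varrho>0$, the conclusions of Theorem \ref{thm:selection} hold for all but finitely many $\eps\in J$. For these $\eps$ and small $\delta>0$, system \eqref{eq:NS} has one steady solution and one or two periodic orbits, and every global solution converges exponentially to one of them.
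\end{theorem}

\begin{proof}
We may assume that $0\in J$. By Lemma \ref{lem:beta} there is $R_1\ge R_0$ such that, for $R\ge R_1$, we have $|\beta|<1$ on an open interval containing $J$. On this interval, $G(0)$ and $G(\frac\pi2)$ are real analytic functions of $\eps$ by \eqref{eq:G} and Lemmas \ref{lem:beta} and \ref{lem:X2}. By Proposition \ref{prop:coefficient}, both have a positive derivative at $\eps=0$. Hence they have only finitely many zeros in $J$, and Theorem \ref{thm:selection} applies to all other $\eps\in J$.
\end{proof}

\end{document}
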